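\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.0in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[prop]{Remark}

\newcommand{\N}{\nabla}
\newcommand{\PP}{\mathcal P}
\newcommand{\KK}{\mathcal K}
\newcommand{\OO}{\mathcal O}
\newcommand{\LL}{\mathcal L}
\newcommand{\IP}[1]{\left\langle #1\right\rangle}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{The range of uniqueness for the $\sigma_k$-Yamabe problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that on a closed three-manifold the $\sigma_2$-Yamabe problem has exactly one solution in every admissible conformal class other than that of the round sphere, as Gursky and Streets proved in dimension four. There are no further cases of uniqueness: for all $3\le k\le n$ we construct open sets of conformal classes on $S^n$ with arbitrarily many solutions. We also give a six-dimensional counterexample to the uniqueness conjecture for the $v_{n/2}$-Yamabe problem.
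\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
In \cite{GS1}, Gursky and Streets discovered that solutions of the $\sigma_2$-Yamabe problem on a four-manifold are unique, apart from the conformal class of the round sphere. The purpose of this paper is to find all dimensions $n$ and all orders $k$ for which such a theorem holds.

Let $(M^n,g)$ be a closed connected Riemannian manifold, $n\ge3$, with Schouten tensor
\[
A=A_g=\frac1{n-2}\Big(\Ric-\frac{R}{2(n-1)}g\Big).
\]
Let $\sigma_k$ be the $k$-th elementary symmetric function of the eigenvalues, and let $\Gamma_k^+=\{\sigma_1>0,\dots,\sigma_k>0\}$. We call $g$ \emph{$k$-admissible} if $g^{-1}A_g\in\Gamma_k^+$ everywhere. By a \emph{solution of the $\sigma_k$-Yamabe problem} in $[g]$ we mean a $k$-admissible metric $\hat g\in[g]$ with
\begin{equation}\label{yamabe}
\sigma_k(\hat g^{-1}A_{\hat g})=1.
\end{equation}
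In the class of the round sphere the solutions are exactly the round metrics of the appropriate radius \cite{V1}. We say that \emph{uniqueness holds for $(n,k)$} if every other conformal class of dimension $n$ containing a $k$-admissible metric contains exactly one solution.

For $k<n/2$ uniqueness fails on $S^1\times S^{n-1}$, by Schoen \cite{Sc} for $k=1$ and Viaclovsky \cite{V1} in general. Stronger multiplicity results in this range are in \cite{Po,ACPW,DLW}. For $k\ge n/2$, admissibility forces positive Ricci curvature and these examples disappear. Here solutions exist and, away from the round sphere, form a compact set \cite{CGY,GV,TW,LN} of total degree $-1$ \cite{LN}, which is consistent with uniqueness.

The theorem of Gursky and Streets \cite[Theorem 1.5]{GS1} says that uniqueness holds for $(4,2)$. Their proof uses the convexity of a functional along the geodesics of a formal metric on the conformal class. He \cite{He} established the $C^{1,1}$ regularity of these geodesics and gave a more direct proof. The uniqueness results that we know of in other dimensions concern special backgrounds. He, Xu and Zhang \cite{HXZ} extended the geodesic method to locally conformally flat manifolds with $n=2k$, and Wu \cite{Wu} recently treated $k=2$ in positive Einstein classes of dimension $n\ge5$.

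\subsection{Uniqueness and nonuniqueness}
Our first result is that uniqueness also holds for $(3,2)$.

\begin{thm}\label{unique}
Let $(M^3,g)$ be a closed connected manifold with $g$ $2$-admissible. If $(M^3,g)$ is not conformally equivalent to the round sphere, then $[g]$ contains exactly one solution of the $\sigma_2$-Yamabe problem.
\end{thm}

The main ingredient is a sharp estimate of Lichnerowicz--Obata type for the operator
\[
\Box\phi=\IP{T_1,\N^2\phi}=\dv(T_1\N\phi),\qquad T_1=\sigma_1(g^{-1}A)g-A.
\]
Alencar, Silva Neto and Zhou \cite{ASZ} estimated its first eigenvalue when $A$ is a Codazzi tensor, which in dimension three means local conformal flatness. We need no such hypothesis.

\begin{thm}\label{eigen}
Let $(M^3,g)$ be a closed connected manifold with $R>0$ and $\sigma_2(g^{-1}A)\ge\kappa$ for a constant $\kappa>0$. Then the first nonzero eigenvalue of $-\Box$ is at least $4\kappa$. Equality holds if and only if $(M^3,g)$ is the round sphere with $\sigma_2(g^{-1}A)=\kappa$.
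\end{thm}

One might now expect uniqueness for all $k\ge n/2$. In fact it fails for every $k\ge3$, even on the sphere and even for the equation $\det(\hat g^{-1}A_{\hat g})=1$.

\begin{thm}\label{many}
Let $n\ge3$ and $N\ge2$. Every $C^1$-neighborhood of the round metric on $S^n$ contains a nonempty $C^\infty$-open set of metrics $g$ with the following properties.
\begin{enumerate}
\item The Schouten tensor of $g$ is positive definite.
\item For every $3\le k\le n$, the class $[g]$ contains at least $N$ solutions of the $\sigma_k$-Yamabe problem.
\end{enumerate}
For generic $g$ in this set, the solutions for a given $k$ are pairwise nonisometric.
\end{thm}

Together with \cite{GS1} and the examples of Schoen and Viaclovsky, this settles every case.

\begin{cor}\label{class}
Let $n\ge3$ and $1\le k\le n$. Uniqueness holds for $(n,k)$ if and only if $k=2$ and $n\in\{3,4\}$.
\end{cor}

Gursky and Streets proposed a different extension of their theorem to dimension $n=2m$, in which $\sigma_m$ is replaced by the renormalized volume coefficient $v_m$. The derivative of $v_m(e^{-2t\phi}g)$ at $t=0$ is $nv_m\phi+\dv(L\N\phi)$ for a symmetric tensor $L$ \cite{Gr}. For a nonspherical conformal class, let $\mathcal C^+_{(A)}$ be the set of metrics in the class for which $v_m>0$, $L>0$, and
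\begin{equation}\label{A}
\int_M v_m^{-1}L(\N\phi,\N\phi)\,dV>n\int_M\phi^2\,dV
\quad\text{whenever }\int_M\phi\,dV=0,\ \phi\not\equiv0.
\end{equation}
They conjectured \cite[Conjecture 1.3]{GS2} that if $\mathcal C^+_{(A)}\neq\emptyset$, then the class contains exactly one metric of constant $v_m$ up to scale. This is false, even if one counts only the solutions lying in $\mathcal C^+_{(A)}$.

\begin{thm}\label{v3}
There is a conformal class on $S^1\times S^2\times S^3$ containing two nonproportional metrics of constant $v_3$, both of which belong to $\mathcal C^+_{(A)}$.
\end{thm}

\begin{rmk}
We do not address the $v_{n/2}$ problem for $n\ge8$. We also do not decide whether the examples of Theorem \ref{many} can be taken $C^\infty$-close to the round metric.
\end{rmk}

Theorems \ref{unique} and \ref{many} are proved by counting the fixed points of the same compact map. Degree theory is a standard tool for existence in this problem \cite{V2,TW,LN}, and here we compute local degrees. In dimension three, Theorem \ref{eigen} shows that each solution of the $\sigma_2$ problem has index one, so there is only one.

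For $k\ge3$ we exploit the fact that $\sigma_k$ vanishes at $(1,1,0,\dots,0)$. We construct metrics whose Schouten tensor nearly has this form on $N$ disjoint regions, which we call wells. Each well is fibered by closed totally geodesic submanifolds of codimension two, and this forces solutions to be almost constant on it. The wells then decouple, and each of them contributes a solution whose conformal factor is larger on that well than on the others.

\subsection{Outline}
In \S\ref{s:back} we collect the estimates we need and introduce the fixed point map. In \S\ref{s:three} we prove Theorems \ref{eigen} and \ref{unique}. We construct the wells in \S\ref{s:wells}, and use them in \S\ref{s:many} to prove Theorem \ref{many} and Corollary \ref{class}. Theorem \ref{v3} is proved in \S\ref{s:v3}.

\section{Background}\label{s:back}

In this section we fix notation and recast \eqref{yamabe} as a fixed point problem.

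\subsection{The Schouten tensor}
The Schouten tensor of $g_u=e^{-2u}g$ is
\begin{equation}\label{Au}
A_u=A+\N^2u+du\otimes du-\tfrac12|\N u|^2g,
\end{equation}
and its derivative in the direction $\phi$ is the Hessian of $\phi$ with respect to $g_u$. Unless another metric is displayed, eigenvalues are taken with respect to $g$. We write $F=\sigma_k^{1/k}$ and call $u$ \emph{admissible} if $A_u\in\Gamma_k^+$. Thus $g_u$ is a constant multiple of a solution exactly when $u$ is admissible and $e^{2u}F(A_u)$ is constant.

We will use one explicit case twice. Let $g=dt^2+\gamma$, where $\gamma$ is an $(n-1)$-dimensional metric with $\Ric_\gamma=(n-2)\gamma$, and let $u=u(t)$. Then $A$ has eigenvalues $(-\frac12,\frac12,\dots,\frac12)$, and \eqref{Au} gives
\begin{equation}\label{cyl}
\sigma_k(A_u)=\binom{n-1}{k-1}\Big(\frac{1-u_t^2}2\Big)^{k-1}\Big(u_{tt}+\frac{n-2k}{2k}(1-u_t^2)\Big).
\end{equation}

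\subsection{Properties of elementary symmetric polynomials}
The following facts are standard \cite{CNS}. The cone $\Gamma_k^+$ is convex, $F$ is concave on it, and the derivative $T_{k-1}(A)$ of $\sigma_k$ at $A\in\Gamma_k^+$ is positive definite. If $A\in\Gamma_k^+$ and $B\ge A$, then $B\in\Gamma_k^+$ and $F(B)\ge F(A)$.

\begin{lemma}\label{alg}
Let $A\in\Gamma_k^+$ with $k\ge3$, and let $V\subset\mathbb R^n$ be a subspace of codimension two.
\begin{enumerate}
\item The trace of $A$ over $V$ is positive.
\item The block diagonal part $A'$ of $A$ with respect to $V^\perp\oplus V$ lies in $\Gamma_k^+$, and $F(A')\ge F(A)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a unit vector $e$ and $j\le k$ we have $\sigma_{j-1}(A|_{e^\perp})=T_{j-1}(A)(e,e)>0$. So the restriction of $A$ to a hyperplane lies in $\Gamma_{k-1}^+$, and restricting twice gives (1). Part (2) follows from concavity, since $A'$ is the average of $A$ and its conjugate by the reflection in $V$.
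\end{proof}

\subsection{A priori estimates}
Consider admissible solutions of
\begin{equation}\label{gen}
F(A_u)=\psi(x,u)>0.
\end{equation}

\begin{prop}[Viaclovsky {\cite[Theorem 1, \S\S4--5]{V2}}]\label{via}
Let $g$ be $k$-admissible.
\begin{enumerate}
\item If $\psi=f(x)e^u$ with $f$ smooth and positive, then \eqref{gen} has a smooth admissible solution.
\item An admissible $C^4$ solution of \eqref{gen} with $|u|\le\Lambda$ satisfies $\|u\|_{C^2}\le C$. The constant depends only on $\Lambda$, on bounds for the geometry of $g$, and on $\inf\psi$ and $\|\psi\|_{C^2}$ over $M\times[-\Lambda,\Lambda]$.
\end{enumerate}
\end{prop}

Higher order bounds then follow from the Evans--Krylov and Schauder estimates \cite{GT}. We will need to know that the gradient bound does not deteriorate as $\psi\to0$, so we recall its proof.

\begin{lemma}\label{grad}
Let $u$ be a smooth admissible solution of \eqref{gen}. If $|u|$, $|\Rm|$, $|\N\Rm|$ and the $C^1$ norm of $\psi$ on $M\times[-\Lambda,\Lambda]$ are at most $\Lambda$, then $|\N u|\le C(n,k,\Lambda)$.
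\end{lemma}

\begin{proof}
Let $F^{ij}$ be the derivative of $F$ at $A_u$. Its trace $\tau$ satisfies $\tau\ge F(g)\ge1$, by concavity and homogeneity. Set
\[
\LL f=F^{ij}\big(\N_i\N_jf+2\N_iu\N_jf-\IP{\N u,\N f}g_{ij}\big).
\]
Differentiating \eqref{gen} and commuting derivatives gives $\LL|\N u|^2\ge-C\tau(1+|\N u|^2)$. Since $F^{ij}(A_u)_{ij}=\psi$, we also have
\[
\LL e^{-u}=e^{-u}\big(F^{ij}A_{ij}-\psi+\tfrac12\tau|\N u|^2\big).
\]
Hence $\LL(|\N u|^2+\lambda e^{-u})\ge\tau(|\N u|^2-C)$ for a large constant $\lambda$. Evaluating at a maximum of $|\N u|^2+\lambda e^{-u}$ proves the lemma.
\end{proof}

For $k>n/2$ the oscillation of $u$ is controlled by admissibility alone.

\begin{prop}[Trudinger--Wang {\cite[Theorem A]{TW}}]\label{harnack}
Let $k>n/2$, and suppose $(M^n,g)$ is not conformally equivalent to the round sphere. There is a constant $C$ such that $\max u-\min u\le C$ for all admissible $u$.
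\end{prop}

\subsection{The fixed point map}
Let $g$ be $k$-admissible, fix $p\in M$, and put $X=\{w\in C^4(M):w(p)=0\}$. For $w\in X$ consider the equation
\begin{equation}\label{aux}
F(A_u)=e^{u-3w}.
\end{equation}
At a maximum of $u-u'$ one has $A_u\le A_{u'}$. It follows that \eqref{aux} has at most one admissible solution, and comparison with constants bounds it in $C^0$. Proposition \ref{via} and elliptic regularity then bound it in $C^{5,\alpha}$ in terms of $\|w\|_{C^4}$. Existence follows by approximating $w$ by smooth functions. We define
\[
\PP:X\to X,\qquad \PP w=u-u(p).
\]
By these bounds and uniqueness, $\PP$ is compact, and it is jointly continuous in $w$ and in the smooth metric $g$.

A function $w\in X$ is fixed by $\PP$ if and only if it is admissible and $F(A_w)=e^{c-2w}$ for some constant $c$. So the fixed points of $\PP$ correspond bijectively to the solutions of \eqref{yamabe} in $[g]$. To compute degrees we fix a smooth $w_0\in X$ and use the homotopy
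\begin{equation}\label{hom}
w=\PP\big(tw+(1-t)w_0\big),\qquad 0\le t\le1.
\end{equation}

\begin{lemma}\label{bound}
Solutions of \eqref{hom} are smooth, and those with $|w|\le\Lambda$ form a bounded subset of $X$.
\end{lemma}

\begin{proof}
Equation \eqref{hom} says that $w$ is admissible and, for some constant $c$,
\begin{equation}\label{hom2}
F(A_w)=\exp\big(c+(1-3t)w-3(1-t)w_0\big).
\end{equation}
Evaluating at a maximum and a minimum of $w$ bounds $c$. Now apply Proposition \ref{via} and elliptic regularity.
\end{proof}

\section{Uniqueness in dimension three}\label{s:three}

In this section $n=3$, $k=2$, and $g$ is $2$-admissible. Since $|A|^2=\sigma_1^2-2\sigma_2<\sigma_1^2$, the tensors
\[
T_1=\sigma_1(A)g-A,\qquad \Ric=\sigma_1(A)g+A
\]
are positive definite. The first is divergence-free by the Bianchi identity, so $\Box$ is elliptic and self-adjoint.

\subsection{The eigenvalue estimate}
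The four-dimensional argument of \cite{GS1} combines a weighted Poincar\'e inequality of Andrews with a pointwise bound of $\sigma_2\Ric^{-1}$ by $T_1$. The bound of that form which one would need in dimension three is false. We repair it by adding a multiple of $\Ric$, and we control the new term by a second use of the Bochner formula.

\begin{lemma}\label{pointwise}
One has $\Ric+4T_1\ge16\,\sigma_2(A)\Ric^{-1}$. The difference of the two sides is positive definite at every point where $A$ is not a multiple of $g$.
\end{lemma}

\begin{proof}
Let $a_1,a_2,a_3$ be the eigenvalues of $A$, in any order, and let $s=a_2+a_3$. On the first eigenvector, $T_1=s$ and $\Ric=2a_1+s>0$. The lemma follows from the identity
\[
(2a_1+s)(2a_1+5s)-16(a_1s+a_2a_3)=(2a_1-s)^2+4(a_2-a_3)^2,
\]
whose right side vanishes only if $a_1=a_2=a_3$.
\end{proof}

The second inequality below is that of Andrews; see \cite[p.~517]{CLN}.

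\begin{lemma}\label{integral}
If $\phi\in C^\infty(M)$ has mean zero, then
\[
\int_M\Ric(\N\phi,\N\phi)\le\int_M\frac{(\Box\phi)^2}{2\sigma_2(A)},
\qquad
\int_M\Ric^{-1}(\N\phi,\N\phi)\ge\frac32\int_M\phi^2.
\]
\end{lemma}

\begin{proof}
The Bochner formula gives, for any $f$,
\begin{equation}\label{bochner}
\int_M\Ric(\N f,\N f)=\int_M\big((\Delta f)^2-|\N^2f|^2\big)=2\int_M\sigma_2(\N^2f).
\end{equation}
On symmetric matrices $\sigma_2$ is a Lorentzian quadratic form with polarization $\frac12\IP{T_1(A),B}$. Since $\sigma_2(A)>0$, the reverse Cauchy--Schwarz inequality $\IP{T_1(A),B}^2\ge4\sigma_2(A)\sigma_2(B)$ holds for every symmetric $B$. Taking $B=\N^2\phi$ and using \eqref{bochner} proves the first inequality.

For the second, solve $\Delta f=\phi$. By \eqref{bochner}, $\int\Ric(\N f,\N f)\le\frac23\int\phi^2$. Hence
\[
\Big(\int_M\phi^2\Big)^2=\Big(\int_M\IP{\N f,\N\phi}\Big)^2\le\frac23\int_M\phi^2\int_M\Ric^{-1}(\N\phi,\N\phi).\qedhere
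\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{eigen}]
Let $\Box\phi=-\mu\phi$ with $\mu>0$ and $\int\phi^2=1$. Then $\phi$ has mean zero and $\int T_1(\N\phi,\N\phi)=\mu$. By Lemmas \ref{pointwise} and \ref{integral},
\[
\frac{\mu^2}{2\kappa}+4\mu\ge\int_M(\Ric+4T_1)(\N\phi,\N\phi)\ge16\kappa\int_M\Ric^{-1}(\N\phi,\N\phi)\ge24\kappa.
\]
That is, $(\mu-4\kappa)(\mu+12\kappa)\ge0$, so $\mu\ge4\kappa$.

If $\mu=4\kappa$, then wherever $\N\phi\ne0$ the tensor $A$ is a multiple of $g$ and $\sigma_2(A)=\kappa$. Such points are dense. Otherwise $\phi=-\mu^{-1}\Box\phi$ would vanish on an open set, contradicting unique continuation. Hence $A=ag$ with $3a^2=\kappa$, so $\Ric=4ag$ and $\Delta\phi=-6a\phi$. This is equality in the Lichnerowicz estimate, and $(M,g)$ is a round sphere by Obata's theorem \cite{Ob}. Conversely, on the round sphere the first spherical harmonics give equality.
\end{proof}

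\subsection{Counting solutions}

\begin{proof}[Proof of Theorem \ref{unique}]
Take $w_0=0$. By Proposition \ref{harnack} and Lemma \ref{bound}, all solutions of \eqref{hom} lie in some open ball $\mathcal B\subset X$. At $t=0$ the map in \eqref{hom} is constant, with value in $\mathcal B$. So the Leray--Schauder degree satisfies $\deg(I-\PP,\mathcal B,0)=1$.

Let $w$ be a fixed point, let $\kappa$ be the constant $\sigma_2(g_w^{-1}A_w)$, and let $\Box$ be the operator of the metric $g_w$. By the implicit function theorem in H\"older spaces, the solution of \eqref{aux} depends differentiably on $w$. Differentiating the logarithm of \eqref{aux} at the fixed point gives
\[
\frac1{2\kappa}\Box\dot u=\dot u-3\dot w.
\]
If we identify $X$ with $C^4(M)/\mathbb R$, the derivative of $\PP$ at $w$ is therefore induced by $3(1-\frac1{2\kappa}\Box)^{-1}$. Its eigenvalues are $6\kappa/(2\kappa+\mu)$, where $\mu$ runs over the nonzero eigenvalues of $-\Box$. Since $(M,g_w)$ is not a round sphere, Theorem \ref{eigen} gives $\mu>4\kappa$, so these numbers all lie in $(0,1)$. By the Leray--Schauder index formula \cite[\S2.8]{Ni}, $w$ is an isolated fixed point of index $+1$.

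The fixed point set is compact, hence finite, and the indices add up to the degree. So there is exactly one fixed point.
\end{proof}

\section{Metrics with wells}\label{s:wells}

In this section we construct the background metrics for Theorem \ref{many}, and we show how their wells constrain admissible functions.

\subsection{The construction}

\begin{prop}\label{wells}
Let $n\ge3$, $N\ge2$, and let $\mathcal U$ be a $C^1$-open neighborhood of the round metric on $S^n$. There exist $\rho,\delta_0>0$, disjoint compact connected sets $Z_1,\dots,Z_N\subset S^n$, and a smooth family of metrics $g_\delta\in\mathcal U$, $0\le\delta\le\delta_0$, with the following properties.
\begin{enumerate}
\item $A_{g_\delta}>0$ everywhere if $\delta>0$, and $A_{g_0}>0$ outside $\bigcup Z_i$.
\item Each $Z_i$ fibers over a two-dimensional disc $\{r\le\rho\}$, with closed fibers. The fibration and the function $r$ are independent of $\delta$. For $g_\delta$, the projection is a Riemannian submersion with totally geodesic fibers, and $r$ is the distance from the center of the disc, which has constant curvature.
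\item On $Z_i$, the horizontal and vertical spaces are eigenspaces of $A_{g_\delta}$, with constant eigenvalues $b_\delta$ and $\delta$ respectively. Here $b_\delta$ is independent of $i$, and $b_\delta\to b_0>0$.
\item For $3\le k\le n$ and $\delta>0$, the constant value $\epsilon=\epsilon(k,\delta)$ of $F(A_{g_\delta})$ on $\bigcup Z_i$ is its minimum over $S^n$. Moreover $\epsilon\to0$ as $\delta\to0$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix a smooth $\chi:[0,\infty)\to[0,1]$ which equals $1$ exactly on $[0,1]$ and vanishes on $[2,\infty)$.

\emph{Step 1: model metrics.} Let $(\Sigma,h)$ be a surface with Gauss curvature $K$. For $n\ge4$ let $\hat h=h+g_{S^{n-2}}$ be the product metric. For $n=3$ let $\hat h=h+\theta^2$ on a circle bundle over $\Sigma$, where $\theta$ is a constant multiple of a connection form and $d\theta=2\,dA_h$. In both cases the projection to $\Sigma$ is a Riemannian submersion with totally geodesic fibers. The horizontal and vertical spaces are eigenspaces of the Ricci tensor, with eigenvalues $K$ and $n-3$ if $n\ge4$, and $K-2$ and $2$ if $n=3$. The horizontal and vertical eigenvalues of the Schouten tensor are therefore
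\begin{align*}
b&=\frac{2K-(n-3)}{2(n-1)},& \nu&=\frac{n(n-3)-2K}{2(n-1)(n-2)}&&\text{if }n\ge4,\\
b&=\frac{K-3}2,& \nu&=\frac{5-K}2&&\text{if }n=3.
\end{align*}
Put $K_E=n-3$ if $n\ge4$ and $K_E=4$ if $n=3$, so that $b=\nu>0$ at $K=K_E$. As $K$ increases, $b$ increases and $\nu$ decreases. For small $\delta\ge0$ let $K_\delta>K_E$ be the value at which $\nu=\delta$. Let $h_E=dr^2+f_E(r)^2d\vartheta^2$ be the metric of constant curvature $K_E$.

\emph{Step 2: placing the model in $S^n$.} Suppose first that $n\ge4$. Near a great $S^{n-2}$ the round metric is
\[
g_S=dr^2+\sin^2r\,d\vartheta^2+\cos^2r\,g_{S^{n-2}}.
\]
The smooth metrics $g_S$ and $\hat h_E$ agree to first order along $\{r=0\}$. We join them with a logarithmic cutoff, in the manner of Gao and Yau \cite{GY}. For small $\lambda>0$ let $\chi_\lambda=\chi(\log r/\log\lambda)$ for $r\le\lambda$, let $\chi_\lambda=1$ elsewhere, and set
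\[
g'=\chi_\lambda g_S+(1-\chi_\lambda)\hat h_E.
\]
We have $r|\N\chi_\lambda|+r^2|\N^2\chi_\lambda|\le C/|\log\lambda|$. So as $\lambda\to0$, the metric $g'$ tends to $g_S$ in $C^1$, and in fixed smooth coordinates $\partial^2g'=\chi_\lambda\partial^2g_S+(1-\chi_\lambda)\partial^2\hat h_E+o(1)$. Curvature is affine in the second derivatives of the metric, so
\[
A_{g'}=\chi_\lambda A_{g_S}+(1-\chi_\lambda)A_{\hat h_E}+o(1).
\]
Fix $\lambda$ so small that $A_{g'}>0$ and $g'\in\mathcal U$, and let $\Sigma$ be the disc $\{r<\lambda^2\}$. If $h=h_E$ outside a compact subset of $\Sigma$, then $\hat h$ extends by $g'$ to a metric on $S^n$. This metric lies in $\mathcal U$ when $h$ is $C^1$-close to $h_E$.

If $n=3$, let $\Sigma=S^2$ be the base of the Hopf fibration, so that the round metric is $h_E+\theta_E^2$ with $d\theta_E=2\,dA_{h_E}$. Given $h$, let $a$ be the ratio of the areas of $h$ and $h_E$. Let $\alpha$ be the coexact $1$-form on $(S^2,h_E)$ with $d\alpha=2\,dA_h-2a\,dA_{h_E}$. Then $\theta=a\theta_E+\alpha$ defines a model metric $\hat h$ on $S^3$, depending smoothly on $h$. By the Schauder estimates, $\hat h\in\mathcal U$ when $h$ is $C^1$-close to $h_E$.

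\emph{Step 3: the wells.} Choose $N$ disjoint closed geodesic discs in $(\Sigma,h_E)$ of a small radius $r_0$. From now on $(r,\vartheta)$ denote polar coordinates in any one of them. For $\rho<r_0/4$ solve
\[
f''+\big(K_E+(K_\delta-K_E)\chi(r/\rho)\big)f=0,\qquad f(0)=0,\quad f'(0)=1.
\]
Uniformly in $\rho$ and $\delta$ we have $f=r+O(r^3)$ and $f'=1+O(r^2)$. As $\rho\to0$, $f$ tends to $f_E$ in $C^1[0,r_0]$ and in $C^\infty[r_0/2,r_0]$, uniformly in $\delta$. Interpolate from $f$ to $f_E$ inside $(r_0/2,r_0)$ with a fixed cutoff, and call the result $\tilde f$. Let $h_\delta=dr^2+\tilde f^2d\vartheta^2$ on each disc, and $h_\delta=h_E$ elsewhere.

Fix $\rho$ small. Then $h_\delta$ is smooth and $C^1$-close to $h_E$. Its curvature equals $K_\delta$ for $r\le\rho$, lies in $[K_E,K_\delta)$ for $\rho<r\le r_0/2$, and is close to $K_E$ elsewhere. Let $g_\delta$ be the metric on $S^n$ determined by $h_\delta$ in Step 2, and let $Z_i$ be the preimage of $\{r\le\rho\}$ in the $i$-th disc. Properties (1)--(3) follow from Step 1.

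Over $\Sigma$ we have $\nu\ge\delta$, and $b$ is an affine function of $\nu$. Hence $\sigma_k(A_{g_\delta})$ is there a polynomial in $\nu$, independent of $\delta$, of the form
\[
\binom{n-2}{k-2}b_0^2\,\nu^{k-2}+O(\nu^{k-1}).
\]
Since $k\ge3$, this polynomial vanishes at $0$ and is increasing on some interval $[0,\nu_1]$. At points where $\nu\ge\nu_1$, and at points not lying over $\Sigma$, the tensor $A_{g_\delta}$ is uniformly positive. This gives (4) for small $\delta_0$.
\end{proof}

\subsection{Estimates on a well}
We now use $g_\delta$, $\delta>0$, as the background metric. Fix $3\le k\le n$ and a point $p_i$ on the central fiber of each $Z_i$. Constants $C$ are independent of $\delta$.

\begin{lemma}\label{well}
Let $u$ be a smooth admissible function on $(S^n,g_\delta)$. Then
\begin{equation}\label{L2}
\int_{Z_i}e^u|\N u|^2\le2\delta\int_{Z_i}e^u.
\end{equation}
Moreover, there is a point $x\in Z_i$ such that
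\begin{equation}\label{goodpoint}
F(A_u)(x)\le(1+C\sqrt\delta)\,\epsilon,\qquad u(x)\ge u(p_i),\qquad \max_{S^n}u\le u(x)+C.
\end{equation}
\end{lemma}

\begin{proof}
Let $Y$ be a fiber. Since $Y$ is totally geodesic, Lemma \ref{alg}(1) and \eqref{Au} give
\[
0<(n-2)\delta+\Delta_Yu+|\N_Yu|^2-\frac{n-2}2|\N u|^2.
\]
Multiply by $e^u$ and integrate over $Y$. The two middle terms combine to $\Delta_Ye^u$ and drop out. Integrating over the disc gives \eqref{L2}.

Next let $\zeta=\sqrt\delta\,r^2/(\rho^2-r^2)$, and let $x$ be a point where $u-\zeta$ attains its maximum over the interior of $Z_i$. Since $\zeta\ge0=\zeta(p_i)$, we have $u(x)\ge u(p_i)$. At $x$ we have $A_u\le A_\zeta$, so $A_\zeta(x)\in\Gamma_k^+$. The vertical block of $A_\zeta$ is $(\delta-\frac12|\N\zeta|^2)g_\delta$, and Lemma \ref{alg}(1) yields $|\N\zeta|^2(x)<2\delta$. This keeps $r(x)$ away from $\rho$, uniformly in $\delta$, and so $|\N^2\zeta|(x)\le C\sqrt\delta$.

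Thus at $x$ the horizontal block of $A_\zeta$ is at most $(b_\delta+C\sqrt\delta)g_\delta$, and the vertical block is at most $\delta g_\delta$. The block diagonal part of $A_\zeta$ is therefore at most $(1+C\sqrt\delta)A_{g_\delta}$, and Lemma \ref{alg}(2) gives the first inequality in \eqref{goodpoint}.

Finally, $u\le u(x)+\zeta\le u(x)+C$ on $\{r\le\rho/2\}$. Since $g_u$ has positive scalar curvature, $\varphi=e^{-(n-2)u/2}$ satisfies $\Delta\varphi\le C\varphi$. The metrics $g_\delta$ form a compact smooth family, so the weak Harnack inequality \cite[Theorem 8.18]{GT} gives
\[
\min\varphi\ge C^{-1}\int_{S^n}\varphi\ge C^{-1}e^{-(n-2)u(x)/2}.
\]
This is the last inequality in \eqref{goodpoint}.
\end{proof}

\section{Nonuniqueness for \texorpdfstring{$k\ge3$}{k at least 3}}\label{s:many}

In this section we attach to each well an open set of functions on which $I-\PP$ has degree one.

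Fix $i$ and $3\le k\le n$, and define $X$ and $\PP$ using $g_\delta$ and the base point $p_i$. Choose a smooth $\xi:S^n\to[0,1]$ which vanishes near $Z_i$ and equals $1$ near the other wells, and put $w_0=4\eta\xi$. The support of $\N\xi$ is disjoint from the wells. So we can fix $\eta>0$ so small that, on the background $g_0$, we have $A_{w_0}>0$ outside the wells. Near the wells $A_{w_0}=A_{g_\delta}$. By Proposition \ref{wells}(4), for small $\delta$ the function $w_0$ is admissible and
\begin{equation}\label{barrier}
G:=\log\frac{F(A_{w_0})}{\epsilon}\ge0.
\end{equation}
Moreover, as $\delta\to0$, $G\to\infty$ uniformly on compact sets disjoint from the wells. Consider the closed convex set
\[
\KK=\{w\in X:\ w\ge w_0-\eta\text{ on }S^n,\ \ w\le\eta\text{ on }Z_i\},
\]
which contains $w_0$.

\begin{prop}\label{trap}
The following holds for all small $\delta>0$. If $w$ solves \eqref{hom} for some $t\in[0,1]$, and $\tilde w=tw+(1-t)w_0$ lies in $\KK$, then
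\[
|w|\le C,\qquad w>w_0-\eta\ \text{ on }S^n,\qquad w<\eta\ \text{ on }Z_i.
\]
\end{prop}

\begin{proof}
After renaming the constant in \eqref{hom2}, we have
\begin{equation}\label{eq}
F(A_w)=\epsilon\,e^{c+w-3\tilde w}.
\end{equation}
Let $x\in Z_i$ be the point given by Lemma \ref{well} for $w$. Then $w(x)\ge0$ and $\tilde w(x)\le\eta$, so for small $\delta$
\begin{equation}\label{up}
c\le c+w(x)\le3\eta+C\sqrt\delta\le4\eta.
\end{equation}
Let $y$ be a minimum point of $w-w_0$. Then $(w-w_0)(y)\le(w-w_0)(p_i)=0$, and $A_w\ge A_{w_0}$ at $y$. Since $\tilde w\ge w_0-\eta$, \eqref{eq} and \eqref{barrier} give
\begin{equation}\label{down}
c\ge c+(w-w_0)(y)\ge2w_0(y)-3\eta+G(y)\ge-3\eta.
\end{equation}
From \eqref{up} and \eqref{down} we obtain $|c|\le4\eta$, $w\ge w_0-7\eta$, $w(x)\le7\eta$, and
\begin{equation}\label{where}
2w_0(y)+G(y)\le7\eta.
\end{equation}
By \eqref{goodpoint}, $|w|\le C$. Lemma \ref{grad}, applied with $\psi(\cdot,z)=\epsilon\exp(c+(1-3t)z-3(1-t)w_0)$, then gives $|\N w|\le C$.

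Now take any sequence of such solutions with $\delta\to0$. After passing to a subsequence, $w$ converges uniformly to a Lipschitz function $w_\infty$, and $y$ converges to a point $y_\infty$. By \eqref{L2}, $w_\infty$ is constant on $Z_i$. As it vanishes at $p_i$, it vanishes on $Z_i$.

By \eqref{where}, $G(y)$ stays bounded, so $y_\infty$ lies in a well. Since $2w_0=8\eta$ on the other wells, \eqref{where} also forces $y_\infty\in Z_i$. Therefore $\max_{Z_i}w\to0$ and $\min(w-w_0)\to w_\infty(y_\infty)=0$. The two strict inequalities follow for all small $\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{many}]
Fix $\delta>0$ so small that Proposition \ref{trap} holds for all $i$ and $k$. For each pair $(i,k)$, Lemma \ref{bound} provides $\Lambda$ such that the functions $w$ in that proposition satisfy $\|w\|_{C^4}<\Lambda$. Let
\[
\OO_{i,k}=\{w\in X:\ w>w_0-\eta\text{ on }S^n,\ \ w<\eta\text{ on }Z_i,\ \ \|w\|_{C^4}<\Lambda\}.
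\]
If $w$ lies in the closure of $\OO_{i,k}$ and solves \eqref{hom}, then $\tilde w\in\KK$ by convexity, so $w\in\OO_{i,k}$. Hence \eqref{hom} has no solution on $\partial\OO_{i,k}$. At $t=0$ the map in \eqref{hom} is constant, and Proposition \ref{trap} with $t=0$ shows that its value $\PP w_0$ lies in $\OO_{i,k}$. Thus
\[
\deg(I-\PP,\OO_{i,k},0)=1.
\]

By compactness and the continuity of $\PP$ in the metric, there is a convex $C^\infty$-open neighborhood of $g_\delta$ in $\mathcal U$ on which $A_g>0$ and none of these finitely many maps has a fixed point on $\partial\OO_{i,k}$. The degrees are constant on this neighborhood. So for each $g$ in it and each $k$ we obtain fixed points $w_i\in\OO_{i,k}$, $i=1,\dots,N$. For $j\ne i$ they satisfy
\[
w_i(p_j)-w_i(p_i)>0>w_j(p_j)-w_j(p_i).
\]
Hence no two of them differ by a constant, and they give $N$ distinct solutions of \eqref{yamabe}.

An isometry between two distinct metrics in $[g]$ is a conformal diffeomorphism of $g$ other than the identity. Liimatainen and Salo \cite{LS} proved that on a closed manifold of dimension at least three, the smooth metrics admitting no such diffeomorphism contain a residual set. This proves the last assertion.
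\end{proof}

\begin{proof}[Proof of Corollary \ref{class}]
Uniqueness holds for $(3,2)$ by Theorem \ref{unique}, and for $(4,2)$ by \cite{GS1}. It fails for $k\ge3$ by Theorem \ref{many}, since a class with nonisometric solutions is not that of the round sphere.

All remaining pairs have $2k<n$, and we recall the examples of \cite{Sc,V1}. On $\mathbb R\times S^{n-1}$, consider the equation $e^{2ku}\sigma_k(A_u)=\sigma_k(A)>0$ for $u=u(t)$. By \eqref{cyl}, it is invariant under $t\mapsto-t$, and its linearization at $u=0$ is $u_{tt}+(n-2k)u=0$. So its small solutions are periodic, and they are admissible. The quotient by the period of a nonconstant one has two solutions in its conformal class.
\end{proof}

\section{Nonuniqueness for the \texorpdfstring{$v_3$}{v3}-Yamabe problem}\label{s:v3}

In this section $n=6$. We prove Theorem \ref{v3} by reducing the equation on a long circle to the ordinary differential equation $U''+Q=e^{-U}$, where $Q>0$ can be prescribed.

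\subsection{Curvature computations}
Let $B_{ij}=\N^l\N_lA_{ij}-\N^l\N_jA_{il}+W_{ikjl}A^{kl}$ be the Bach tensor. We use the following facts from \cite{Gr}. First,
\[
v_3=\sigma_3(A)+\tfrac16\IP{A,B},\qquad L=T_2(A)+\tfrac16B.
\]
Second, $e^{-2u}B_{g_u}-B_g$ is a linear combination of contractions of the Cotton tensor with $\N u$ and of $W(\N u,\cdot,\N u,\cdot)$. In particular $v_3(g_u)$ is of second order in $u$.

For small $z$, let $\gamma_z$ be the product of the round metrics on $S^2$ and $S^3$ with Ricci curvatures $4+3z$ and $4-2z$. Consider
\[
g=dt^2+\gamma_{z(t)},\qquad u=u(t),\qquad \Phi=e^{-6u}v_3(g_u).
\]
Then $\Phi$ is a smooth function of $z,z_t,\dots,\partial_t^4z$, $u_t$ and $u_{tt}$. Give $\partial_t^jz$ the weight $j+1$ and $\partial_t^ju$ the weight $j$.

\begin{lemma}\label{expand}
The Taylor expansion of $\Phi$ at the origin is $\frac52u_{tt}+\frac54z^2$ plus terms of weight at least three. At the origin $L$ is positive definite, and $L(\partial_t,\partial_t)=\frac52$.
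\end{lemma}

\begin{proof}
Suppose first that $z$ is constant and $u=0$. Then $A$ is parallel, with eigenvalues $-\frac12$, $\frac12+\frac34z$ and $\frac12-\frac12z$ of multiplicities $1$, $2$ and $3$. List them as $a_1,\dots,a_6$, and let $K_{ij}$ be the sectional curvatures in a corresponding frame. Since $K_{ij}=0$ between different factors, and $\Ric_{ii}=4a_i+\tr A$,
\[
B_{ii}=\sum_{j\ne i}a_j(K_{ij}-a_i-a_j)=6a_i^2-|A|^2.
\]
Here $\tr A=2$, $|A|^2=\frac32+\frac{15}8z^2$ and $\tr A^3=\frac12+\frac{45}{16}z^2+\frac{15}{32}z^3$. Hence
\[
\Phi=\tfrac16\big((\tr A)^3-4|A|^2\tr A+8\tr A^3\big)=\tfrac54z^2+\tfrac58z^3.
\]

Next suppose $z\equiv0$. The Bach and Cotton tensors of $g$ vanish, and so does $W(\partial_t,\cdot,\cdot,\cdot)$. So $g_u$ has zero Bach tensor, and \eqref{cyl} gives $\Phi=\frac52(1-u_t^2)^2u_{tt}$.

These two cases determine the coefficients of all monomials of weight at most two except $z_t$ and $zu_t$. Those coefficients vanish by invariance under $t\mapsto-t$. Finally, at the origin $L=T_2(A)$, whose eigenvalues are $(\frac52,\frac12,\dots,\frac12)$.
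\end{proof}

\subsection{The limit equation}

\begin{lemma}\label{ode}
There is a smooth $Q>0$ on $\mathbb R/2\pi\mathbb Z$ such that $U''+Q=e^{-U}$ has two distinct solutions $U_\pm$ with the following property: the first eigenvalue of $H_\pm=-\frac{d^2}{ds^2}-e^{-U_\pm}$ is negative, and all others are positive.
\end{lemma}

\begin{proof}
For small $\beta>0$ let $\omega=\beta\cos s+\beta^3\cos3s$, and let $\ell=\cos3s/\cos s=2\cos2s-1$. The function $-\omega''/\omega=(1+9\beta^2\ell)/(1+\beta^2\ell)$ is smooth and positive. Define smooth functions $U_\pm$ by
\[
e^{-U_\pm}=\frac{-\omega''}{\omega}\cdot\frac{\pm\omega}{e^{\pm\omega}-1}.
\]
Then $U_+-U_-=\omega$ and $e^{-U_+}-e^{-U_-}=\omega''$. So $Q=e^{-U_\pm}-U_\pm''$ does not depend on the sign, and $Q=1+O(\beta)>0$.

Since $U_-(s)=U_+(s+\pi)$, it suffices to consider $H_+$. With $H_0=-\frac{d^2}{ds^2}-1$, we have
\[
H_+=H_0+\beta q_1+\beta^2q_2+O(\beta^3),\qquad q_1=\tfrac12\cos s,\quad q_2=-8\ell-\tfrac1{12}\cos^2s.
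\]
The spectrum of $H_0$ is $-1,0,0,3,\dots$, so only the double eigenvalue $0$ needs attention. The operator $H_+$ preserves parity. On even and on odd functions, $0$ is a simple eigenvalue of $H_0$, with eigenfunction $\phi=\cos s$ or $\phi=\sin s$. In both cases $\IP{q_1\phi,\phi}=0$ in $L^2$, so the perturbed eigenvalue is
\[
\frac{\IP{q_2\phi,\phi}-\IP{q_1\phi,H_0^{-1}(q_1\phi)}}{\IP{\phi,\phi}}\,\beta^2+O(\beta^3).
\]
For $\phi=\cos s$ the coefficient is $-\frac1{16}+\frac5{48}=\frac1{24}$. For $\phi=\sin s$ it is $(16-\frac1{48})-\frac1{48}$. Both are positive, so the lemma holds for small $\beta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{v3}]
Take $Q$ from Lemma \ref{ode}. For small $\epsilon>0$ let $s=\epsilon t\in\mathbb R/2\pi\mathbb Z$, and put
\[
z=\epsilon\sqrt{Q(s)/3},\qquad u=U(s)/6.
\]
By Lemma \ref{expand}, the equation $v_3(g_u)=\frac5{12}\epsilon^2$ takes the form
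\[
U''+Q+\epsilon E(\epsilon,s,U',U'')=e^{-U},
\]
where $E$ is smooth up to $\epsilon=0$. The operators $H_\pm$ are invertible. So the implicit function theorem gives smooth solutions $U_\pm^\epsilon$ converging to $U_\pm$ in $C^2$ as $\epsilon\to0$. The two resulting metrics in $[g]$ are distinct and have the same positive constant $v_3$, so they are not proportional. By Lemma \ref{expand}, their tensors $L$ are positive definite, uniformly for small $\epsilon$.

It remains to check \eqref{A}, that is, that the nonzero eigenvalues of $-v_3^{-1}\dv(L\N\,\cdot\,)$ exceed $6$. This operator commutes with the action of $SO(3)\times SO(4)$. We may therefore treat separately the functions with mean zero on every slice $\{s\}\times S^2\times S^3$ and the functions of $s$ alone.

For the former, the Poincar\'e inequality on the slices bounds the Rayleigh quotient below by $C^{-1}\epsilon^{-2}$. For $\phi=\phi(s)$, Lemma \ref{expand} gives $L(\N\phi,\N\phi)=(\frac52+o(1))\epsilon^2e^{6u}(\phi')^2$, so the Rayleigh quotient is
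\[
(6+o(1))\,\frac{\int(\phi')^2\,ds}{\int e^{-U_\pm}\phi^2\,ds},
\]
with $o(1)$ uniform in $\phi$. Since $H_\pm$ has only one nonpositive eigenvalue, the second min-max value of the last fraction is greater than $1$. Hence \eqref{A} holds for both metrics when $\epsilon$ is small.
\end{proof}

\end{document}
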